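\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bb}{\mathbb{B}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\tY}{\widetilde{Y}}

\newtheorem{introthm}{Theorem}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{introdef}{Definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Large subvarieties of singular ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

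\begin{abstract}
We prove that every subvariety of codimension at most $c$ in a compact quotient of the complex $n$-ball is of general type, once $n$ is large in terms of $c$. The lattice may have torsion and need not be arithmetic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

If a cocompact lattice acts freely on a bounded symmetric domain, then all the subvarieties of the quotient are of general type. Torsion can destroy this property completely: several of the compact ball quotients of Deligne and Mostow are rational~\cite{DM86}. The effect of torsion tends to fade as the dimension grows. Tai proved that Siegel modular varieties of large dimension are of general type~\cite{Tai82}, and Ma proved the same for orthogonal modular varieties~\cite{Ma18}. For the ball, Horinaga, Maeda and Yamauchi treated arithmetic lattices over imaginary quadratic fields of odd discriminant less than $-3$, in even dimension greater than $207$~\cite{HMY25}. Further arithmetic cases appear in~\cite{HM26}. Kapovich conjectured that the quotient by any lattice of ${\rm PU}(n,1)$ is of general type for $n$ large~\cite{Kap22}. This is a complex analogue of Vinberg's theorem on hyperbolic reflection groups~\cite{Vin84}.

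Less is known about subvarieties. That a variety is of general type gives information only about its subvarieties through very general points, and even Lang's conjecture would leave out a proper closed subset. For neat non-uniform lattices of ${\rm PU}(n,1)$, Cadorel showed that the subvarieties of dimension at least six are of general type~\cite{Cad22}, building on work of Bakker and Tsimerman~\cite{BT18}. In the presence of torsion, there are sufficient conditions for the subvarieties outside an exceptional set to be of general type~\cite{CRT19,Cad22,CDG22}. They require information on the isotropy groups or the existence of suitable automorphic forms, and neither is available for an arbitrary lattice.

Our main result settles the problem for subvarieties of bounded codimension in compact ball quotients of large dimension. No hypothesis on the torsion is needed, and there is no exceptional set.

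\begin{introthm}\label{thm:main}
For every integer $c\geq 0$ there is an integer $n_0(c)$ with the following property. Suppose that:
\begin{enumerate}
\item $n\geq n_0(c)$,
\item $\Gamma<{\rm PU}(n,1)$ is a cocompact lattice, and
\item $Z\subset \bb^n/\Gamma$ is an irreducible subvariety of codimension at most $c$.
\end{enumerate}
Then any resolution of $Z$ has big canonical divisor.
\end{introthm}

The subvariety $Z$ may be arbitrarily singular, and it may lie in the branch locus. The case $c=0$ is Kapovich's prediction for cocompact lattices. With the following terminology, the theorem takes a shorter form.

\begin{introdef}
A \emph{compact ball quotient} is a projective variety $\bb^n/\Gamma$, where $\Gamma<{\rm PU}(n,1)$ is a cocompact lattice. We forget the orbifold structure. A projective variety is \emph{of general type in codimension $c$} if all its irreducible subvarieties of codimension at most $c$ are of general type.
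\end{introdef}

\begin{letterthm}
Compact ball quotients of large dimension are of general type in codimension $c$.
\end{letterthm}

We give two applications. The first concerns quotients of manifolds which need not be locally symmetric.

\begin{introthm}\label{thm:ci}
Let $M$ be a compact complex hyperbolic manifold of dimension $n\geq \max\{n_0(c),c+2\}$. Let $M=H_0\supset H_1\supset\dots\supset H_c=H$, where each $H_i$ is a smooth ample divisor in $H_{i-1}$. Then $H/G$ is of general type for every finite group $G\leqslant{\rm Aut}(H)$.
\end{introthm}

The second concerns rational maps. For a rational map $f\colon W\dashrightarrow X$, we denote by ${\rm Ex}(f)\subset X$ the image of the union of the positive-dimensional fibers of the graph of $f$ over $W$.

\begin{introthm}\label{thm:maps}
Let $X$ be a compact ball quotient of dimension at least $n_0(c)$, and let $W$ be a smooth projective variety. For every rational map $f\colon W\dashrightarrow X$, the set ${\rm Ex}(f)$ has codimension greater than $c$.
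\end{introthm}

To prove Theorem~\ref{thm:main}, we construct an automorphic form of small weight on a cover of $Z$ which vanishes along the fixed loci of the elliptic elements of age less than $c+1$. As in~\cite{Tai82}, we count the conditions that this imposes. We bound their number by the volumes of certain tubes, in the spirit of Hwang and To~\cite{HT02}. Widening a tube multiplies its volume by a factor exponential in $n$, so it remains to control how much the wider tubes overlap. Here we use the commutator estimate of Frobenius and Zassenhaus, whose constant does not depend on the dimension, and the polynomial method for sets with few distances~\cite{Koo76}. Tubes around mirrors were compared with the total volume, for real Coxeter polytopes, by Raimbault~\cite{Rai22}.

The proof yields a computable but enormous $n_0(c)$. We do not treat non-uniform lattices, and we obtain nothing about subvarieties of small dimension.

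\section{Preliminaries}

This section contains the estimates used in the proof of the main theorem. We work over $\cc$ and write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Whenever $n$ is required to be large, the bound is independent of the lattice and of the subvariety.

\subsection{The ball and its isometries}

We begin by fixing notation. Let $V=\cc^{n+1}$ carry a Hermitian form $\langle\,,\rangle$ of signature $(n,1)$. The ball $\bb=\bb^n$ is the set of negative lines. We represent a point $x\in \bb$ by a vector with $\langle x,x\rangle=-1$, and define the distance by $\cosh d(x,y)=|\langle x,y\rangle|$. The form $\langle v,v\rangle+2|\langle v,x\rangle|^2$ is positive definite. We denote the corresponding operator norm by $\|\cdot\|_x$ and the trace norm by $\|\cdot\|_{1,x}$. For $A\in{\rm End}(V)$ and $g\in {\rm U}(n,1)$, the Cartan decomposition gives
\begin{equation}\label{eq:norms}
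\|A\|_y\leq e^{2d(x,y)}\|A\|_x,\qquad \|g\|_x=\|g^{-1}\|_x=e^{d(x,gx)}.
\end{equation}

The tautological line bundle $\lambda$ has curvature $\omega=-dd^c\log(-\langle z,z\rangle)$, and $\pi\omega$ is the K\"ahler form of our metric. On smooth quotients we regard $\lambda=\frac{1}{n+1}K$ as a $\qq$-line bundle. For non-zero vectors $v_j$, we have
\begin{equation}\label{eq:psh}
dd^c\log\sum_j|\langle x,v_j\rangle|^2\geq\omega.
\end{equation}
Let $N\subset V$ be a positive definite subspace with orthonormal basis $e_j$, and let $D\subset\bb$ be the subball defined by $N^\perp$. We set
\[
s_N(x)=\sum_j|\langle x,e_j\rangle|^2=\sinh^2d(x,D).
\]
If ${\rm pr}\colon\bb\to D$ is the linear projection, then
\begin{equation}\label{eq:cosh}
dd^c\log(1+s_N)=\omega-{\rm pr}^*\omega\leq\omega.
\end{equation}

Let $\Gamma<{\rm PU}(n,1)$ be a cocompact lattice and let $\tG$ be its preimage in ${\rm U}(n,1)$. As $\Gamma$ has no parabolic elements, every element of $\tG$ is diagonalizable. The commutator subgroup of $\tG$ lies in ${\rm SU}(n,1)$, so it is discrete. For $\gamma\in\Gamma$ and $r>0$, the set $\{d(x,\gamma x)\leq r\}$ is compact modulo the centralizer of $\gamma$.

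\begin{definition}
An element $g\in\tG$ is \emph{elliptic} if $g\neq 1$ and $g$ fixes a negative vector. Each non-trivial element of finite order of $\Gamma$ has a unique elliptic lift. We put $N_g={\rm im}(g-1)$ and let $D_g\subset\bb$ be the fixed subball. The space $N_g$ has an orthonormal basis $e_j$ with $ge_j=e^{2\pi i\theta_j}e_j$ and $0<\theta_j<1$. The rational numbers $\theta_j$ are the \emph{angles} of $g$, and $\dim N_g$ is its \emph{rank}. We set
\[
\age(g)=\sum_j\theta_j,\qquad q_g(x)=\sum_j\theta_j|\langle x,e_j\rangle|^2.
\]
\end{definition}

From $g-1=\sum_j(e^{2\pi i\theta_j}-1)\langle\,\cdot\,,e_j\rangle e_j$, we obtain
\begin{equation}\label{eq:q}
\|g-1\|_{1,x}\leq 2\pi\bigl(\age(g)+2q_g(x)\bigr),\qquad \cosh d(x,gx)\leq 1+2\pi q_g(x).
\end{equation}

There are finitely many conjugacy classes of elliptic elements. Let $\theta_{\min}>0$ be a lower bound for their angles, and define $R$ by $\sinh^2R=4/\theta_{\min}$. By residual finiteness, we can fix a normal subgroup $\Gamma'\leqslant\Gamma$ of finite index whose non-trivial elements move every point by more than $4R$. The group $\Gamma/\Gamma'$ acts on the projective manifold $X'=\bb/\Gamma'$.

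\begin{lemma}\label{lem:embed}
Let $D=D_g$ with $g$ elliptic, and let $\Lambda_D$ be the stabilizer of $D$ in $\Gamma'$. Then $\Lambda_D$ is the centralizer of $g$ in $\Gamma'$. The quotient by $\Lambda_D$ of the $R$-neighborhood of $D$ embeds in $X'$.
\end{lemma}

\begin{proof}
Suppose that $\gamma\in\Gamma'$ and that $x$ is within distance $R$ of both $D$ and $\gamma D$. Then $g^{-1}\gamma g\gamma^{-1}$ defines an element of $\Gamma'$ which moves $x$ by at most $4R$, so this element is trivial. By the uniqueness of elliptic lifts, $\gamma g\gamma^{-1}=g$. In particular, $\gamma D=D$.
\end{proof}

For the rest of the section, $Y\subset X'$ is an irreducible subvariety of dimension $p\geq n/2+1$ which is not fixed pointwise by any non-trivial element of $\Gamma/\Gamma'$. Thus no component of its preimage $\tY\subset\bb$ lies in a subball $D_g$. Volumes on $Y$ and $\tY$ are computed with $\omega^p$, so that $\vol(Y)=\lambda^p\cdot Y$. We write $\E(h)$ for the average over $Y$ of a $\Gamma'$-invariant function $h$.

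\subsection{Elements close to the identity}

We collect some facts about operators close to the identity. The first is a form of the classical commutator argument of Frobenius and Zassenhaus.

\begin{lemma}\label{lem:commute}
Consider a group of diagonalizable operators on a finite-dimensional Hilbert space, whose commutator subgroup is discrete. Any two elements $a,b$ of this group with $\|a-1\|,\|b-1\|\leq 1/8$ commute.
\end{lemma}

\begin{proof}
If $\|h-1\|\leq 1/8$, then
\[
\|[h,a]-1\|\leq 2\|h-1\|\|a-1\|\|h^{-1}\|\|a^{-1}\|\leq\tfrac12\|h-1\|,
\]
and likewise for $b$. By discreteness, all sufficiently long iterated commutators of $a$ and $b$ are trivial. Hence $\langle a,b\rangle$ is nilpotent, and its irreducible finite-dimensional representations are monomial~\cite[Chapter 1]{Weh73}. If a monomial matrix has a non-trivial cycle, the eigenvalues belonging to that cycle sum to zero. The eigenvalues of $a$ and $b$ have positive real part, so $a$ and $b$ are diagonal on each composition factor. Thus these factors are one-dimensional and $[a,b]$ is unipotent. Being diagonalizable, it is trivial.
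\end{proof}

\begin{lemma}\label{lem:net}
For $T,\delta>0$ there is $C=C(T,\delta)\geq1$ with the following property. The operators of trace norm at most $T$ on a Hilbert space of dimension $n+1$ can be divided into at most $C^n$ sets of diameter less than $\delta$ for the operator norm.
\end{lemma}

\begin{proof}
Such an operator is within $\delta/4$ of an operator of rank at most $r=\lceil 4T/\delta\rceil$ and norm at most $T$. The latter is a product of matrices of sizes $(n+1)\times r$ and $r\times(n+1)$, of norm at most $\sqrt T$. These range over balls in normed spaces of real dimension $2r(n+1)$, and the usual volume bound for nets applies.
\end{proof}

\begin{definition}
For $k\leq n/2$, let $\tG_k$ be the set of $\gamma\in\tG$ with $1\leq \rank(\gamma-1)\leq k$. It maps injectively to $\Gamma\setminus\{1\}$. We let $\nu_k(x,\epsilon)$ be the number of $\gamma\in\tG_k$ with $\|\gamma-1\|_x<\epsilon$, and we put
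\[
\nu_k(x)=\nu_k(x,1/8),\qquad \rho_k(x)=\min\bigl(\{1/8\}\cup\{\|\gamma-1\|_x\mid \gamma\in\tG_k\}\bigr).
\]
\end{definition}

\begin{lemma}\label{lem:pointwise}
We have $\nu_k(x)\leq (n+1)^k\rho_k(x)^{-2k}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:commute}, the elements counted by $\nu_k(x)$ are diagonal in a common basis. Choose $k$ vectors of this basis, and consider those elements which fix all the other basis vectors. The ratio of two distinct such elements lies in $\tG_k$, so they are at distance at least $\rho_k(x)/2$. They lie in a ball of radius $1/8$ in an affine space of real dimension $2k$. Hence there are at most $(1+1/(2\rho_k(x)))^{2k}\leq\rho_k(x)^{-2k}$ of them.
\end{proof}

\subsection{Volume growth on subvarieties}

We now show that $\rho_k$ is small only on an exponentially small part of $Y$. This is a statement of Kazhdan--Margulis type. We deduce it from a monotonicity inequality of Lelong type (compare~\cite{HT02}).

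\begin{lemma}\label{lem:growth}
Let $\varphi$ and $f$ be functions on $\bb$ which are invariant under a subgroup $\Lambda\leqslant \Gamma'$. Assume that:
\begin{enumerate}
\item $dd^c\varphi\geq\omega$, and $\varphi\not\equiv-\infty$ on each component of $\tY$,
\item $f$ is locally Lipschitz, with sublevel sets compact modulo $\Lambda$, and
\item on $\{t_0\leq f\leq t_1\}$, the function $\varphi$ is smooth and $|\nabla\varphi||\nabla f|\leq A$.
\end{enumerate}
Then $v(t)=\vol((\tY\cap\{f<t\})/\Lambda)$ satisfies $v(t_1)\geq e^{4p(t_1-t_0)/A}v(t_0)$.
\end{lemma}

\begin{proof}
Let $t_0\leq t<t+\delta\leq t_1$. Let $\chi$ equal one on $\{f\leq t\}$, vanish on $\{f\geq t+\delta\}$, and be affine in $f$ in between. Stokes' formula on a resolution of $\tY/\Lambda$ gives
\[
v(t)\leq\int\chi\, dd^c\varphi\wedge\omega^{p-1}
=-\frac1{4p}\int(\nabla^Y\chi\cdot\nabla^Y\varphi)\,\omega^p
\leq\frac{A}{4p\delta}\bigl(v(t+\delta)-v(t)\bigr).
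\]
We iterate this inequality and let $\delta$ tend to zero.
\end{proof}

\begin{proposition}\label{prop:thin}
Fix $k$ and $0<\epsilon\leq 2^{-8}$. If $n$ is large in terms of $k$ and $\epsilon$, then
\[
\E(\nu_k)\leq n^{k+1}\quad\text{and}\quad \E(\nu_k\mathbf 1_{\{\rho_k<\epsilon\}})\leq(256\epsilon)^{n/4}.
\]
\end{proposition}

\begin{proof}
Let $\gamma\in\tG_k$, let $\Lambda$ be its centralizer in $\Gamma'$, and set $f(x)=\log\|\gamma-1\|_x$. By~\eqref{eq:norms}, $f$ is $2$-Lipschitz and its sublevel sets are compact modulo $\Lambda$. Let $v_\gamma$ be the function $v$ of Lemma~\ref{lem:growth}. We claim that
\begin{equation}\label{eq:vgamma}
v_\gamma(t')\geq e^{2p(t'-t-2)/3}v_\gamma(t)\quad\text{for } t'\geq t+2.
\end{equation}
If $\gamma$ is loxodromic, with null eigenvectors $\xi$ and $\xi'$, we take $\varphi=\log|\langle x,\xi\rangle\langle x,\xi'\rangle|$. This function is $\Lambda$-invariant, $dd^c\varphi=\omega$, and $|\nabla\varphi|\leq 2$. Otherwise, $\gamma$ has a fixed subball $D$, and we take $\varphi=\log\sinh^2d(x,D)$. At each point of $D$, the norm of $\gamma-1$ equals its spectral radius, so $f$ attains its minimum there. We may assume that $v_\gamma(t)>0$. Then $\{f\geq t+2\}$ is at distance at least one from $D$, and $|\nabla\varphi|\leq 2\coth 1<3$ on this set. In both cases, Lemma~\ref{lem:growth} applies on $[t+2,t']$ with $A=6$. This proves~\eqref{eq:vgamma}.

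The integral of $\nu_k(\cdot,\delta)$ over $Y$ is the sum of the numbers $v_\gamma(\log\delta)$ over the $\Gamma'$-conjugacy classes in $\tG_k$. Set $\mu=\E(\nu_k)$, which is finite by compactness. For $\delta\leq 1/64$, we get
\[
\E(\mathbf 1_{\{\rho_k<\delta\}})\leq\E(\nu_k(\cdot,\delta))\leq(64\delta)^{n/4}\mu.
\]
We apply Lemma~\ref{lem:pointwise} on the sets $\{2^{-j-1}\epsilon\leq\rho_k<2^{-j}\epsilon\}$. For $n$ large, this gives
\[
\E(\nu_k\mathbf 1_{\{\rho_k<\epsilon\}})\leq\sum_{j\geq0}(n+1)^k(2^{j+1}/\epsilon)^{2k}(2^{6-j}\epsilon)^{n/4}\mu\leq(128\epsilon)^{n/4}\mu.
\]
For the value $\epsilon=2^{-8}$, it follows that $\mu\leq\mu/2+2^{16k}(n+1)^k$. Hence $\mu\leq n^{k+1}\leq 2^{n/4}$ for $n$ large, and both assertions follow.
\end{proof}

\subsection{Weighted centers}

We introduce the vanishing conditions that we will impose, and we bound their cost by the volume of a tube.

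\begin{definition}
A \emph{weighted center} $\mathcal C$ consists of:
\begin{enumerate}
\item the fixed subball $D=D_g$ of an elliptic element,
\item an orthogonal decomposition $N_g=N_1\oplus\dots\oplus N_h$ into non-zero $\Lambda_D$-invariant \emph{blocks}, and
\item a non-empty finite set $\mathcal W\subset\qq^h$ of \emph{weights}, with all entries at least $\theta_{\min}/2$.
\end{enumerate}
It \emph{covers} an elliptic element $g'$ if $D_{g'}=D$ and, for some $w\in\mathcal W$, each $N_i$ is spanned by eigenvectors of $g'$ with angles at least $w_i$.
\end{definition}

Write $s=(s_1,\dots,s_h)$, where $s_i=s_{N_i}$, and let $|\alpha|$ be the sum of the entries of a vector $\alpha$. We attach to $\mathcal C$ a polyhedron and a family of tubes:
\[
P=\{\alpha\in\mathbb R^h_{\geq0}\mid w\cdot\alpha\geq1\text{ for all }w\in\mathcal W\},\qquad U_{\mathcal C}(t)=\{x\in\bb\mid s(x)\notin tP\}.
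\]
By Lemma~\ref{lem:embed}, $U_{\mathcal C}(2)/\Lambda_D$ embeds in $X'$. For $t\leq 2$, we denote by $v_{\mathcal C}(t)$ the volume of the part of $Y$ lying in the image of $U_{\mathcal C}(t)$.

Let $\mathfrak b_i$ be the ideal sheaf generated by the linear forms $\langle\,\cdot\,,v\rangle$ with $v\in N_i$. Choose a positive integer $\ell$ such that $\ell P$ has integral vertices. Let $\mathfrak a$ be the sum of the ideals $\mathfrak b^\alpha=\prod_i\mathfrak b_i^{\alpha_i}$ over these vertices. It is $\Lambda_D$-invariant with zero set $D$, so it defines an ideal sheaf on $X'$. On the normalized blow-up $\widehat Y$ of $Y$ along $\mathfrak a$, we write $\mathfrak a\mathcal O_{\widehat Y}=\mathcal O_{\widehat Y}(-\ell E)$. The \emph{cost} of $\mathcal C$ at level $t$ is the intersection number
\[
b_{\mathcal C}(t)=\lambda^p-(\lambda-tE)^p
\]
on $\widehat Y$.

\begin{lemma}\label{lem:cost}
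For $0<t\leq1$, the class $\lambda-tE$ is nef and $b_{\mathcal C}(t)\leq v_{\mathcal C}(t)$.
\end{lemma}

\begin{proof}
For $\alpha\in\mathbb R^h_{\geq0}$, set
\[
u_\alpha=\sum_{\alpha_i>0}\alpha_i\log\frac{s_i}{\alpha_i}-(1+|\alpha|)\log\frac{1+|s|}{1+|\alpha|}.
\]
By the concavity of the logarithm, $u_\alpha\leq0$, with equality where $s=\alpha$. By~\eqref{eq:psh} and~\eqref{eq:cosh}, $\omega+dd^cu_\alpha\geq0$.

Let $K=tP\cap\{|\alpha|\leq r\}$, where $r$ is so large that $K$ contains the vertices of $tP$ and $|s|\leq r$ on $U_{\mathcal C}(2t)$. On this tube, define $\psi=\max_{\alpha\in K}u_\alpha$. The function $u_\alpha(x)$ is upper semicontinuous in $(\alpha,x)$, so $\psi$ is $\omega$-plurisubharmonic. It vanishes outside $U_{\mathcal C}(t)$. Hence it extends by zero to an $\omega$-plurisubharmonic function on $X'$.

Near $D$, the function $\psi$ differs by a bounded amount from the maximum of $\sum_i\alpha_i\log s_i$ over the vertices of $tP$. Therefore, on a resolution of $\widehat Y$, we have $\omega+dd^c\psi=t[E]+\Theta$, where $\Theta$ is a positive current with locally bounded potentials. It follows that $\lambda-tE$ is nef and that $(\lambda-tE)^p=\int\Theta^p$. Since $\Theta=\omega$ outside the closure of the tube, this integral is at least $\vol(Y)-v_{\mathcal C}(t')$ for every $t'>t$. Applying this at levels increasing to $t$, with $t'=t$, gives the inequality.
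\end{proof}

\subsection{Elliptic elements of small rank}

An elliptic element $g$ is covered by the center $\mathcal C_g$ whose blocks are the eigenspaces of $g$ in $N_g$, and whose only weight is given by the angles of $g$. Its tubes are the sets $\{q_g<t\}$. For bounded rank, the total cost of these centers is small.

\begin{proposition}\label{prop:small}
Fix $k_0\geq1$. If $n$ is large in terms of $k_0$, then
\[
\sum_g b_{\mathcal C_g}(1/p)\leq\tfrac13\vol(Y),
\]
where $g$ runs over the $\Gamma'$-conjugacy classes of elliptic elements of rank at most $k_0$.
\end{proposition}

\begin{proof}
Put $k=2k_0$, and let $C_1=C(3k_0,1/16)$ be the constant of Lemma~\ref{lem:net}. Set
\[
\epsilon=2^{-8}C_1^{-4},\qquad J=\bigl\lfloor(13/\epsilon)^{2k^2}\bigr\rfloor,
\]
and choose $0<\tau\leq1$ with $e^{4J\sqrt\tau}\leq2$. Let $\mathcal G(x)$ be the set of elliptic elements $g$ of rank at most $k_0$ with $q_g(x)<\tau$. By~\eqref{eq:norms} and~\eqref{eq:q}, they satisfy $\|g^{\pm1}\|_x\leq e^{4\sqrt\tau}$. We bound the size of $\mathcal G(x)$ in two cases.

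\textit{Case 1:} Suppose that $\rho_k(x)\geq\epsilon$. Take $g,g'\in\mathcal G(x)$. For each $\gamma\in\langle g,g'\rangle$, the operator $\gamma-1$ is a linear combination of the operators $\langle\,\cdot\,,v\rangle v'$ with $v,v'\in N_g+N_{g'}$. So it has rank at most $k$, and it lies in a fixed space of real dimension at most $2k^2$. The elements given by words of length at most $J$ satisfy $\|\gamma^{\pm1}\|_x\leq2$. Hence they are $\epsilon/2$-separated and lie in a ball of radius $3$, so there are at most $J$ of them. In a group with more than $J$ elements, the words of length at most $J$ represent more than $J$ elements. We deduce that $\langle g,g'\rangle$ has order at most $J$.

If $g\neq g'$, then $\tr(g^{-1}g'-1)$ is thus a non-empty sum of at most $k$ numbers $\zeta-1$, where $\zeta\neq1$ is a root of unity of order at most $J$. These sums form a finite set $\Sigma$ which depends only on $k_0$ and does not contain zero. The polynomial
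\[
F_g(A)=\prod_{\sigma\in\Sigma}\bigl(\tr(g^{-1}A-1)-\sigma\bigr)
\]
on ${\rm End}(V)$ vanishes on $\mathcal G(x)\setminus\{g\}$ but not at $g$. So the $F_g$ are linearly independent, and $|\mathcal G(x)|\leq(n+2)^{2|\Sigma|}$.

\textit{Case 2:} Suppose that $\rho_k(x)<\epsilon$, so that $\nu_k(x)\geq1$. The elements of $\mathcal G(x)$ satisfy $\|g-1\|_{1,x}\leq3k_0$. Divide them into at most $C_1^n$ sets of diameter less than $1/16$. If $g\neq g'$ belong to the same set, then $g^{-1}g'$ is counted by $\nu_k(x)$. Therefore $|\mathcal G(x)|\leq2C_1^n\nu_k(x)$.

By Proposition~\ref{prop:thin} and the choice of $\epsilon$, the two cases give
\[
\sum_gv_{\mathcal C_g}(\tau)=\E(|\mathcal G|)\vol(Y)\leq\bigl((n+2)^{2|\Sigma|}+2\bigr)\vol(Y).
\]
Each function $s_j=|\langle x,e_j\rangle|^2$ satisfies $|\nabla s_j|=2\sqrt{s_j(1+s_j)}$. Hence
\[
|\nabla q_g|\leq2\bigl(\sqrt{k_0q_g}+q_g\bigr)\leq4\sqrt{k_0q_g}\quad\text{where } q_g\leq1.
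\]
We apply Lemma~\ref{lem:growth} on $[\tau/2,\tau]$ with $f=q_g$, $\varphi=\log q_g$ and $A=16k_0$. For $1/p\leq\tau/2$, it gives, together with Lemma~\ref{lem:cost},
\[
b_{\mathcal C_g}(1/p)\leq v_{\mathcal C_g}(\tau/2)\leq e^{-p\tau/(8k_0)}v_{\mathcal C_g}(\tau).
\]
Since $p\geq n/2$, the exponential factor outweighs the polynomial one.
\end{proof}

\subsection{Elliptic elements of large rank}

An element of bounded age and large rank has many small angles. There may be too many such elements to cover them one at a time, so we gather them into clusters.

\begin{proposition}\label{prop:large}
For every $c\geq0$ there is an integer $k_0$ such that the following holds when $n$ is large in terms of $c$ and $p\geq n-c$. There is a $\Gamma'$-invariant family of weighted centers, finite modulo $\Gamma'$, such that:
\begin{enumerate}
\item every elliptic element of age less than $c+1$ and rank greater than $k_0$ is covered by a member of the family, and
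\item $\sum_{\mathcal C}b_{\mathcal C}(1/p)\leq\frac13\vol(Y)$, where $\mathcal C$ runs over the $\Gamma'$-orbits.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $a=c+1$, $T=2\pi(a+4)$ and $\delta=1/(24(1+T)^3)$. Let $C_2=C(T,\delta)$ be the constant of Lemma~\ref{lem:net}. Choose $\eta$, the reciprocal of a positive integer, with $2\pi\eta\leq1/8$ and $2\eta\leq(6C_2)^{-2}$. Put $k_0=a/\eta+c$. Let $\mathcal H$ be the set of elliptic elements of age less than $a$ and rank greater than $k_0$.

\textit{Step 1:} We construct the centers. For $g\in\mathcal H$ and $i\geq0$, let $N^i\subset N_g$ be spanned by the eigenvectors with angle in $[i\eta,(i+1)\eta)$. We call the sequence $(N^i)_{i\geq0}$ the \emph{label} of $g$. The spaces $N^i$ with $i\geq1$ have total dimension $k_+\leq a/\eta$, so $\dim N^0>c$.

The elements of $\mathcal H$ with a given label have the same fixed subball $D$. They generate a finite group which preserves $N^0$. By Lemma~\ref{lem:commute}, their restrictions to $N^0$ commute. We take as blocks their common eigenspaces in $N^0$, which we call \emph{light}, and the non-zero $N^i$ with $i\geq1$, which we call \emph{heavy}. All of them are $\Lambda_D$-invariant by Lemma~\ref{lem:embed}. Each $g$ with this label gives a weight $w$: its entry at a light block is the angle of $g$, and its entry at $N^i$ is $i\eta$. We obtain one center for each label. It covers every $g$ with that label, and $q_g\leq2\,w\cdot s$.

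\textit{Step 2:} We prove that $-E-\eta^{-1}\lambda$ is pseudo-effective on each irreducible component $S$ of $E$, for each of these centers.

All the weights agree on the heavy blocks. Hence $P$ is defined by $m_+(\alpha_+)+m_0(\alpha_0)\geq1$, where $m_+$ is a linear form in the heavy coordinates and $m_0$ is a minimum of linear forms in the light coordinates. If $(\alpha_+,\alpha_0)\in P$ and $m=m_+(\alpha_+)\in(0,1)$, then this point is a convex combination of the points $(\alpha_+/m,0)$ and $(0,\alpha_0/(1-m))$ of $P$. If $m\geq1$, then $(\alpha_+,0)\in P$. So each vertex of $P$ is either purely heavy or purely light. Accordingly, we write $\mathfrak a=\mathfrak a_++\mathfrak a_0$.

Suppose that $\ord_S\mathfrak a_0>\ord_S\mathfrak a$. Locally over $X'$, the monomial generators of $\mathfrak a$ define a finite map from $\widehat Y$ to the product of $X'$ with a projective space. On the image of $S$, the coordinates coming from $\mathfrak a_0$ vanish. The other coordinates are monomials of weighted degree $\ell$ in the $k_+$ heavy variables, and these parametrize a projective variety of dimension at most $k_+-1$. As $S$ lies over $D$, we get
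\[
p-1=\dim S\leq\dim D+k_+-1=n-\dim N^0-1<n-c-1,
\]
a contradiction.

Thus $\ord_S\mathfrak b^\alpha=\ord_S\mathfrak a$ for some light vertex $\alpha$ of $\ell P$. The light entries of the weights are less than $\eta$, so $|\alpha|\geq\ell/\eta$. Let $\sigma$ be a local equation of $\ell E$. Near $S$, the functions $\sum_i\alpha_i\log s_i-\log|\sigma|^2$ are the local potentials of a singular metric on $\mathcal O(-\ell E)$. Each of them is $|\alpha|$ times a potential of $\omega$, plus the logarithm of a sum of squares of moduli of holomorphic functions which do not all vanish on $S$. Hence $-\ell E-|\alpha|\lambda$ is pseudo-effective on $S$, which proves the claim.

\textit{Step 3:} We bound the cost of a single center. The class $H=\lambda-E$ is nef by Lemma~\ref{lem:cost}. Let $t=1/p$, which we may assume to be at most $\eta$. Since $\lambda-tE=(1-t)\lambda+tH$, Step 2 shows that $2\eta H-\lambda$ and $2\eta H-(\lambda-tE)$ are pseudo-effective on each component of $E$. All the classes in the following products are nef, so
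\[
b_{\mathcal C}(t)=t\sum_{j=0}^{p-1}E\cdot(\lambda-tE)^j\cdot\lambda^{p-1-j}\leq(2\eta)^{p-1}E\cdot H^{p-1}.
\]
The same expansion at level one gives $E\cdot H^{p-1}\leq b_{\mathcal C}(1)\leq v_{\mathcal C}(1)$. As $p-1\geq n/2$, we conclude that
\begin{equation}\label{eq:gain}
b_{\mathcal C}(1/p)\leq(6C_2)^{-n}v_{\mathcal C}(1).
\end{equation}

\textit{Step 4:} We show that certain commutators have bounded rank. Let $g\in\mathcal H$, and assume that $u\in\tG$ commutes with $g^{-1}ug$. We claim that
\[
\rank(g^{-1}ug-u)\leq k_1:=16a+8.
\]
Choose a common eigenbasis of $u$ and $g^{-1}ug$. For a vector $v$ of this basis, $v$ and $gv$ are eigenvectors of $u$, with eigenvalues $\beta_v$ and $\beta'_v$, say. The rank in question is the number $r$ of basis vectors with $\beta_v\neq\beta'_v$. An element of ${\rm U}(n,1)$ has at most two eigenvalues off the unit circle, counted with multiplicity. So at least $r-4$ of these vectors satisfy $|\beta_v|=|\beta'_v|=1$.

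By a random choice, there is a set $I$ of eigenvalues such that at least a quarter of the latter vectors satisfy $\beta_v\in I$ and $\beta'_v\notin I$. Let $L$ be their span. Eigenspaces of $u$ with distinct eigenvalues of modulus one are orthogonal, so $\langle gv,v\rangle=0$ for all $v\in L$. On the other hand, fewer than $4a$ angles of $g$ are at least $1/4$. Hence the Hermitian form ${\rm Re}\langle gv,v\rangle$ is positive definite on a subspace of codimension at most $4a+1$. It follows that $(r-4)/4\leq\dim L\leq4a+1$, as claimed.

\textit{Step 5:} We count the tubes $U_{\mathcal C}(1)$ containing a point $x$. Each of them comes from the label of some $g\in\mathcal H$ with $q_g(x)<2$. By~\eqref{eq:q}, these elements satisfy $\|g-1\|_{1,x}\leq T$. Divide them into at most $C_2^n$ sets of diameter less than $\delta$.

Fix one of these sets and an element $g$ of it, and write its elements as $gu$. Then $u$ and $g^{-1}ug$ are within $1/24$ of the identity. By Lemma~\ref{lem:commute}, all these operators commute. By Step 4, the element $\kappa(u)=g^{-1}ugu^{-1}$ is either trivial or counted by $\nu_{k_1}(x)$. If $\kappa(u)=\kappa(u')$, then $u^{-1}u'$ commutes with both $g$ and $u$, so $gu$ commutes with $gu'$. Hence our set is a union of at most $1+\nu_{k_1}(x)$ commuting families.

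A commuting family has a common eigenbasis, and each space $N^i$ of each of its members is spanned by a subset of this basis. So the family has at most $2^{n+1}((n+2)/\eta)^{a/\eta}$ labels. For $n$ large, Proposition~\ref{prop:thin} now gives
\[
\sum_{\mathcal C}v_{\mathcal C}(1)\leq C_2^n\,2^{n+1}\Bigl(\frac{n+2}{\eta}\Bigr)^{a/\eta}\E(1+\nu_{k_1})\vol(Y)\leq(3C_2)^n\vol(Y).
\]
By~\eqref{eq:gain}, the total cost is at most $2^{-n}\vol(Y)$.
\end{proof}

\section{Proof of the main theorem}

We now combine the two cost estimates. To pass from an automorphic form to the bigness of the canonical divisor, we twist the induced volume form by the norm of the form, as in~\cite{CRT19,Cad22}. We use the following consequence of~\cite[Theorem 1.2]{Bou02}: a line bundle on a projective manifold is big if it has a singular metric whose curvature is a positive current which is a K\"ahler form on some non-empty open set.

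\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p=\dim Z$. The argument has four steps.

\textit{Step 1:} We reduce to the case where the generic isotropy along $Z$ is trivial. Let $Z_0\subset\bb$ be an irreducible component of the preimage of $Z$, and let $\Phi\leqslant\Gamma$ be its pointwise stabilizer. The fixed set of the finite group $\Phi$ is a subball $D\supset Z_0$, of dimension at least $n-c$. The normalizer of $\Phi$ in $\Gamma$ acts cocompactly on $D$ with kernel $\Phi$, and it contains the stabilizer of $Z_0$. So the image of $Z_0$ in the resulting quotient of $D$ is birational to $Z$. At the price of increasing $n_0(c)$ by $c$, we may assume that $\Phi$ is trivial.

Choose $\Gamma'$ as in Section 2, and let $Y$ be the image of $Z_0$ in $X'$. For $n$ large, $Y$ satisfies the standing assumptions of that section. Its stabilizer $G\leqslant\Gamma/\Gamma'$ acts faithfully on $Y$, and $Y/G$ is birational to $Z$.

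\textit{Step 2:} We construct the automorphic form. Take $k_0$ and the centers given by Proposition~\ref{prop:large}, and add the centers $\mathcal C_g$ for the elements $g$ of rank at most $k_0$. Every elliptic element of age less than $c+1$ is then covered. By Propositions~\ref{prop:small} and~\ref{prop:large}, the total cost at level $1/p$ is at most $\frac23\vol(Y)$.

Let $Y^\nu$ be the normalization of $Y$. For $m$ sufficiently divisible, $H^0(Y^\nu,m\lambda)$ has dimension $\vol(Y)m^p/p!+o(m^p)$. For each center, $\lambda-E/p$ is nef. By asymptotic Riemann--Roch, the subspace $H^0(\widehat Y,m(\lambda-E/p))$ has codimension $b_{\mathcal C}(1/p)m^p/p!+o(m^p)$. There are finitely many centers modulo $\Gamma'$. Hence, for some $m$, there is a non-zero section $\sigma$ of $m\lambda$ which lies in all these subspaces.

\textit{Step 3:} We analyze the ramification. Let $Z'$ be a projective resolution of $Z$, and let $Y'\to Z'$ be its normalization in the function field of $Y$. The group $G$ acts on $Y'$ with quotient $Z'$. Let $F\subset Y'$ be a prime divisor with ramification index $e$ and local equation $t$. The rational map $Y'\dashrightarrow X'$ is defined at a general point of $F$. We call $F$ \emph{harmless} if the pull-back of $\omega^p$ is $O(|t|^{2(e-1)})$ near such a point. This property is invariant under $G$. We claim that
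\begin{equation}\label{eq:order}
\ord_F(\sigma)\geq me/p\quad\text{if $F$ is not harmless.}
\end{equation}

If $F$ is not harmless, then $e\geq2$. The inertia group of $F$ has a generator which multiplies $t$ by $\exp(2\pi i/e)$ modulo $t^2$. Lift the image of a general point of $F$ to a point $y\in\bb$, and lift this generator to an elliptic element $g$ fixing $y$. Choose ball coordinates $z_1,\dots,z_n$ centered at $y$ with $g^*z_j=\exp(2\pi i\theta_j)z_j$, where the $\theta_j$ are the angles of $g$ or zero. Since $g$ acts trivially on $F$, we have $\ord_F(z_j)\equiv e\theta_j\pmod e$ whenever $z_j$ is not identically zero. In all cases,
\begin{equation}\label{eq:coords}
\ord_F(z_j)\geq e\theta_j.
\end{equation}

For a set $I$ of $p$ indices, the form $\bigwedge_{j\in I}dz_j$ therefore vanishes along $F$ to order at least $e\sum_{j\in I}\theta_j-1$. As $I$ omits at most $c$ indices, $\sum_{j\in I}\theta_j\geq\age(g)-c$. If $\age(g)\geq c+1$, then $F$ would be harmless. So $\age(g)<c+1$, and $g$ is covered by one of our centers, with some weight $w$. By~\eqref{eq:coords}, $\ord_F\mathfrak b_i\geq ew_i$ for all $i$. Since $w\cdot\alpha\geq\ell$ on $\ell P$, we get $\ord_F\mathfrak a\geq e\ell$. The choice of $\sigma$ now gives~\eqref{eq:order}.

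\textit{Step 4:} We construct a positively curved metric on $K_{Z'}$. Consider the singular volume form
\[
\Psi=\Bigl(\prod_{\gamma\in G}|\sigma|\circ\gamma\Bigr)^{\frac{2p}{m|G|}}\omega^p
\]
on $Y'$, where $|\sigma|$ is the norm for the invariant metric on $\lambda$. It is $G$-invariant, so it descends to $Z'$. By Step 3, $\Psi=O(|t|^{2(e-1)})$ near a general point of every prime divisor $F$. The pull-back of a smooth volume form of $Z'$ vanishes there to exactly this order. So the density $e^\phi$ of $\Psi$, in local coordinates of $Z'$, is bounded near the general points of all the divisors of $Z'$.

By the Gauss equation, the local density of $\omega^p$ on a $p$-dimensional complex submanifold of $\bb$ satisfies $dd^c\log\omega^p\geq(p+1)\omega$. Away from the zeros of $\sigma$, we have $dd^c\log|\sigma|^2=-m\omega$. Hence $\phi$ is smooth and
\[
dd^c\phi\geq(p+1)\omega-p\omega=\omega>0
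\]
on a dense Zariski open subset of $Z'$. The function $\phi$ is locally bounded above in codimension one, so it extends plurisubharmonically across the complement. Thus $\Psi$ defines a singular metric on $K_{Z'}$ whose curvature is positive, and K\"ahler on a dense open set. By Boucksom's theorem, $K_{Z'}$ is big.
\end{proof}

\section{Quotients of complete intersections}

The first application follows by extending automorphisms to the ambient manifold.

\begin{proof}[Proof of Theorem~\ref{thm:ci}]
By the Lefschetz theorem, the inclusion $\iota\colon H\to M$ induces an isomorphism of fundamental groups. Let $g\in G$. By Mostow rigidity, there is a unique isometry $\hat g$ of $M$ such that $\hat g\circ\iota$ is homotopic to $\iota\circ g$. Both maps are harmonic for the induced K\"ahler metric on $H$. Homotopic harmonic maps from a compact manifold to a negatively curved one coincide, unless their image is a point or a closed geodesic~\cite{Har67}. Hence $\hat g$ extends $g$. An isometry of $M$ is either holomorphic or anti-holomorphic, so $\hat g$ is holomorphic.

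In this way, $G$ acts on $M$. Then $H/G$ is a subvariety of codimension $c$ in the compact ball quotient $M/G$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Rational maps to ball quotients}

The second application uses the absence of an exceptional set in Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:maps}]
Resolve $f$ by a sequence $W'\to W$ of blow-ups with smooth centers. The fibers of $W'\to W$ are rationally chain connected, and they surject onto the fibers of the graph of $f$ over $W$. The latter embed in $X$. So every point of the closed set ${\rm Ex}(f)$ lies on a rational curve contained in ${\rm Ex}(f)$. It follows that each irreducible component of ${\rm Ex}(f)$ is uniruled. By Theorem~\ref{thm:main}, it has codimension greater than $c$.
\end{proof}

\begin{thebibliography}{HMY25}

\bibitem[BT18]{BT18} B.~Bakker and J.~Tsimerman, \emph{The Kodaira dimension of complex hyperbolic manifolds with cusps}, Compos. Math. \textbf{154} (2018).

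\bibitem[Bou02]{Bou02} S.~Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. \textbf{13} (2002).

\bibitem[Cad22]{Cad22} B.~Cadorel, \emph{Subvarieties of quotients of bounded symmetric domains}, Math. Ann. \textbf{384} (2022).

\bibitem[CDG22]{CDG22} B.~Cadorel, S.~Diverio and H.~Guenancia, \emph{On subvarieties of singular quotients of bounded domains}, J. Lond. Math. Soc. \textbf{106} (2022).

\bibitem[CRT19]{CRT19} B.~Cadorel, E.~Rousseau and B.~Taji, \emph{Hyperbolicity of singular spaces}, J. \'Ec. polytech. Math. \textbf{6} (2019).

\bibitem[DM86]{DM86} P.~Deligne and G.~D.~Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986).

\bibitem[Har67]{Har67} P.~Hartman, \emph{On homotopic harmonic maps}, Canad. J. Math. \textbf{19} (1967).

\bibitem[HM26]{HM26} S.~Horinaga and Y.~Maeda, \emph{On the singularities and the Kodaira dimension of unitary Shimura varieties}, arXiv:2609.18146.

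\bibitem[HMY25]{HMY25} S.~Horinaga, Y.~Maeda and T.~Yamauchi, \emph{The Kodaira dimension of even-dimensional ball quotients}, arXiv:2507.22203.

\bibitem[HT02]{HT02} J.-M.~Hwang and W.-K.~To, \emph{Volumes of complex analytic subvarieties of Hermitian symmetric spaces}, Amer. J. Math. \textbf{124} (2002).

\bibitem[Kap22]{Kap22} M.~Kapovich, \emph{A survey of complex hyperbolic Kleinian groups}, In the tradition of Thurston II, Springer, 2022.

\bibitem[Koo76]{Koo76} T.~H.~Koornwinder, \emph{A note on the absolute bound for systems of lines}, Indag. Math. \textbf{38} (1976).

\bibitem[Ma18]{Ma18} S.~Ma, \emph{On the Kodaira dimension of orthogonal modular varieties}, Invent. Math. \textbf{212} (2018).

\bibitem[Rai22]{Rai22} J.~Raimbault, \emph{Coxeter polytopes and Benjamini--Schramm convergence}, arXiv:2209.03002.

\bibitem[Tai82]{Tai82} Y.-S.~Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. \textbf{68} (1982).

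\bibitem[Vin84]{Vin84} E.~B.~Vinberg, \emph{Absence of crystallographic groups of reflections in Lobachevski\u{\i} spaces of large dimension}, Trudy Moskov. Mat. Obshch. \textbf{47} (1984).

\bibitem[Weh73]{Weh73} B.~A.~F.~Wehrfritz, \emph{Infinite linear groups}, Springer, 1973.

\end{thebibliography}

\end{document}
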